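\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\bX}{\overline{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

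\title[The resolvent with a filtered boundary]{On the resolvent of a manifold with filtered boundary at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J50; Secondary: 35P25, 58H05, 22E25, 35H20}
\keywords{Resolvent; filtered manifolds; Rockland condition; resonances}

\begin{document}

\begin{abstract}
We determine how far the resolvent of the Laplacian continues meromorphically on a manifold whose boundary at infinity is an arbitrary filtered manifold. The answer is a Rockland condition on the osculating groups. It contains the continuation theorems of Mazzeo--Melrose and Epstein--Melrose--Mendoza, and it is sharp away from the negative half-integers and integers. We make the condition explicit in depth two, where it shows that the resolvent typically has a natural boundary.
\end{abstract}

\maketitle

\section{Introduction}

The resolvent
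\[ R(s)=\bigl(\Delta-s(Q-s)\bigr)^{-1} \]
of an asymptotically hyperbolic manifold of dimension $Q+1$ continues meromorphically to the complement of a discrete subset of $\CC$. This theorem of Mazzeo and Melrose \cite{MM}, completed by Guillarmou \cite{Gui}, is the foundation of scattering theory on such manifolds.

Epstein, Melrose and Mendoza \cite{EMM} proved the analogue for asymptotically complex hyperbolic metrics. There the boundary is a contact manifold, and the scattering operator belongs to its Heisenberg calculus \cite{GS}. Both proofs start from the explicit resolvent of a symmetric space. For this reason \cite{EMM} requires the metric to be complex hyperbolic to leading order at every boundary point; see hypotheses (H2)--(H4) in \cite[\S3]{GS}. Vasy \cite{Vas} and Warnick \cite{War} found Fredholm proofs for even asymptotically hyperbolic metrics, and Quan adapted Vasy's method to the complex case (see the account in \cite{Cun}). The resolvent is also known explicitly on Damek--Ricci spaces \cite{MW}.

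Every closed filtered manifold is the boundary at infinity of metrics of the same kind. One takes the Lie algebroid of the tangent groupoid of van Erp and Yuncken \cite{vEY}, and adjoins the generator of the dilations, as Debord and Skandalis \cite{DS} did in the unfiltered case. The deformation parameter then becomes a boundary defining function. Analysis in the presence of both a boundary and a Lie filtration is the problem raised at the end of \cite{vEY}. The models at infinity are now solvable groups which vary from point to point and have no explicit resolvent. We show that representation theory nevertheless decides how far $R(s)$ continues.

\subsection{Statement of results}

Let $\bX$ be a compact connected manifold with interior $X$, whose boundary $M$ has positive dimension and carries a Lie filtration $0=H^0\le H^1\le\dots\le H^r=TM$. Write $\fn_p=\bigoplus_i\fn_p^i$, with $\fn^i=H^i/H^{i-1}$, for the osculating Lie algebra at $p\in M$, $N_p$ for its group, and $\delta_\lambda$ for the dilations. Put $Q=\sum_i i\dim\fn^i_p$. Fix a collar $[0,1)\times M$ and extend its coordinate $x$ to a smooth function which is positive on $X$.

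Let $\cV$ consist of the smooth vector fields on $\bX$ which on the collar have the form $\varphi\, x\partial_x+\XX$, where $\varphi$ is smooth, $\XX$ is tangent to the level sets of $x$, and $\partial_x^k\XX|_{x=0}$ is a section of $H^k$ for all $k\geq0$. This is the module of sections of a Lie algebroid over $\bX$. Its fibre at $p\in M$ is the Lie algebra $\fs_p=\RR E_0\ltimes\fn_p$, where $E_0=x\partial_x$.

\begin{definition}
An \emph{asymptotically Heintze metric} is a smooth Euclidean metric $g$ on this Lie algebroid such that $|dx/x|_g=1$ on $M$. It is \emph{graded} if $E_0,\fn^1_p,\dots,\fn_p^r$ are mutually orthogonal for all $p\in M$.
\end{definition}

Such a $g$ is a complete Riemannian metric on $X$. The basic graded example is $x^{-2}dx^2+\sum_ix^{-2i}h_i$, where the $h_i$ are arbitrary metrics on the summands of a splitting of $TM$.

Let $\Delta\ge0$ be the Laplacian of $g$. We put $s=Q/2+\nu$ and
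\[ T(\nu)=x^{-s}\bigl(\Delta-s(Q-s)\bigr)^{-1}x^s,\qquad \re\nu>Q/2, \]
acting on the space $\dot C^\infty(\bX)$ of smooth functions vanishing to infinite order on $M$. A family of operators is \emph{finitely meromorphic} if it is meromorphic and its polar coefficients are continuous operators of finite rank.

Choose an orthonormal basis $e_0,\dots,e_n$ of $\fs_p$ with $e_0\in E_0+\fn_p$ and $e_1,\dots,e_n\in\fn_p$, and set
\begin{equation}\label{eq:Lp}
 \cL_p(\nu)=-\sum_{i=0}^ne_i^2-2\nu e_0\in U(\fs_p).
\end{equation}
Let $\pi$ be a unitary representation of $N_p$ on $\cK_\pi$, with smooth vectors $\cK^\infty_\pi$. Then $\fs_p$ acts on $\cK_\pi^\infty$-valued functions of $x$ by
\[ \rho_\pi(E_0)=x\partial_x,\qquad \rho_\pi(Y)=\pi(\delta_xY)\quad(Y\in\fn_p). \]
Let $\cS_\pi$ be the space of smooth maps $[0,\infty)\to\cK_\pi^\infty$ which decay rapidly at infinity with all their derivatives.

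\begin{definition}
A number $\nu\in\CC$ is an \emph{osculating resonance} if $\rho_\pi(\cL_p(\nu))$ fails to be injective on $\cS_\pi$ for some $p\in M$ and some nontrivial irreducible unitary representation $\pi$ of $N_p$. We write $\Sigma$ for the set of osculating resonances.
\end{definition}

\begin{theorem}\label{thm:main}
Let $g$ be any asymptotically Heintze metric. The set $\Sigma$ is closed and lies in $\{\re\nu\le0\}$. Let $\Omega$ be the component of $\CC\setminus\Sigma$ containing the right half-plane.
\begin{enumerate}
\item[(a)] The family $T(\nu):\dot C^\infty(\bX)\to C^\infty(\bX)$ continues finitely meromorphically to $\Omega$.
\item[(b)] It continues no further, except possibly at negative integers and half-integers. Precisely, let $\nu_0\in\partial\Omega$ with $-2\nu_0\notin\{1,2,\dots\}$, and let $V\subseteq\Omega$ be a connected open set with $\nu_0\in\overline V$. There is no disc $U$ centred at $\nu_0$ to which $T|_{V\cap U}$ extends finitely meromorphically.
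\end{enumerate}
\end{theorem}

For $\tau\in(\fn_p^2)^*$, define the skew endomorphism $J_\tau$ of $\fn^1_p$ by $g(J_\tau Y,Y')=\tau([Y,Y'])$. Write its nonzero eigenvalues as $\pm ib_1(\tau),\dots,\pm ib_d(\tau)$ with $b_i>0$. We say that the Levi forms are \emph{isospectral} if, on the bundle $\{|\tau|=1\}$, the maps $J_\tau$ are invertible and their eigenvalues are locally constant. Let $\NN_0=\{0,1,\dots\}$, and let $\Sigma_2$ be the union of $-\frac12-\NN_0$ and the set of numbers
\begin{equation}\label{eq:res}
 -1-2j-\frac12\Bigl(|\xi|^2+\sum_i(2n_i+1)b_i(\tau)\Bigr),
\end{equation}
where $j,n_i\in\NN_0$, $|\tau|=1$ and $\xi\in\ker J_\tau$.

\begin{theorem}\label{thm:graded}
Suppose that $g$ is graded.
\begin{enumerate}
\item[(a)] In every depth, $\Sigma_2\subseteq\Sigma\subseteq\{\re\nu\le-\frac12\}$. In particular $T$ continues across the critical line $\re\nu=0$.
\item[(b)] If $r\le2$, then $\Sigma=\Sigma_2$ and $\Omega=\CC\setminus\Sigma_2$.
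\item[(c)] If $T$ continues finitely meromorphically to the complement of a closed discrete set, then the Levi forms are isospectral. The converse holds if $r\le2$.
\end{enumerate}
\end{theorem}

Thus continuation to almost the whole plane is a special feature of the classical geometries. For instance, if $H^1$ has odd rank and $H^2\ne H^1$, it fails for every graded metric.

\begin{remark}
Theorem \ref{thm:main}(b) concerns the resolvent together with its boundary expansions, and makes no claim about its restriction to compact subsets of $X$. Some exceptions in (b) are necessary, since even asymptotically hyperbolic metrics have a resolvent meromorphic on $\CC$ \cite{Gui}. We do not compute $\Sigma$ in depth three or more.
\end{remark}

As in \cite{Vas,War}, we regard smoothness up to the boundary as the outgoing condition. We measure this smoothness by an ideal in the algebra generated by $\cV$ (Section \ref{sec:ideals}), which turns the problem into a uniformly elliptic system. If the Fredholm estimate fails, then the system has a solution in a unitary representation of a solvable group, and such a solution is automatically Schwartz (Sections \ref{sec:I} and \ref{sec:II}). Section \ref{sec:III} gives the converse. No parametrix is needed. The theorems are proved in Sections \ref{sec:resolvent} and \ref{sec:graded}.

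The passage to the boundary follows the limit operator method for Lie manifolds; see \cite{CNQ}. The induction which produces smooth vectors is modelled on proofs of the Rockland conjecture by Helffer--Nourrigat \cite{HN} and Mohsen \cite{Moh}. The latter also uses the extension of $N_p$ by its dilations.

\section{The Lie algebroid at infinity}\label{sec:algebroid}

Let $X_1,\dots,X_n$ be a frame of $TM$ near $p$, adapted to the filtration, with weights $w_a$. By \cite[\S\S5--7]{vEY}, the fields
\[ E_0=x\partial_x,\qquad E_a=x^{w_a}X_a \]
form a local basis of $\cV$, and their brackets at $p$ are those of $\fs_p$. Let $\Diff_\cV$ be the algebra generated by $\cV$ and $C^\infty(\bX)$. Since $\cV$ maps $C^\infty(\bX)$ into $xC^\infty(\bX)$, freezing coefficients at $p$ is a homomorphism $A\mapsto A_p$ from $\Diff_\cV$ onto the complex enveloping algebra $U(\fs_p)$. We realize $U(\fs_p)$ on $(0,\infty)\times N_p$ by the same formulas, with $X_a$ replaced by the corresponding left-invariant field $X_a^p$. Let $S_p$ be the simply connected group of $\fs_p$. For $E\in\cV$ or $E\in\fs_p$, put $c(E)=x^{-1}E(x)$.

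Let $\Theta_h(y)=\exp(\sum_ah^{w_a}y_aX_a)p$. The nilpotent approximation theorem (see \cite{CP}) says that
\begin{equation}\label{eq:approx}
 \Theta_h^*(h^{w_a}X_a)=X_a^p+\sum_bc_{ab}(h,y)X_b^p,
\end{equation}
where $c_{ab}$ is smooth in $(p,h,y)$ and vanishes at $h=0$. The charts $(x,y)\mapsto(hx,\Theta_hy)$ therefore show that $X$ has bounded geometry.

Put $\cH=L^2(X,x^Q\,d\mathrm{vol}_g)$. On the collar, this measure is a smooth positive multiple of $\frac{dx}x\,dy$, where $dy$ is a smooth density on $M$. So the divergence of an element of $\cV$ for this measure vanishes on $M$. Let $\cH^m$ be the Sobolev space defined by $m$ derivatives from $\cV$. By bounded geometry, the usual elliptic regularity estimates and interpolation inequalities hold on this scale.

The Riemannian divergence of $E\in\cV$ equals $-Qc(E)$ on $M$. Hence $\Delta_p=-\sum e_i^2+Qe_0$. It follows that
\[ \cL(\nu)=x^{-s}\bigl(\Delta-s(Q-s)\bigr)x^s \]
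is an elliptic element of $\Diff_\cV$, polynomial in $\nu$, which freezes to \eqref{eq:Lp}. Its constant term vanishes on $M$, so
\[ P(\nu)=x^{-1}\cL(\nu) \]
preserves $C^\infty(\bX)$. This is the operator we shall invert. For $\varphi\in C^\infty(M)$ and $j\geq 1$,
\begin{equation}\label{eq:indicial}
 P(\nu)(x^j\varphi)=-j(j+2\nu)x^{j-1}\varphi+O(x^j).
\end{equation}
Consequently, if $-2\nu\notin\{1,2,\dots\}$, then Borel's lemma gives for every $f\in C^\infty(\bX)$ a function $v(\nu)\in C^\infty(\bX)$ with
\begin{equation}\label{eq:borel}
 f-P(\nu)v(\nu)\in\dot C^\infty(\bX).
\end{equation}
One can choose $v$ holomorphic on any disc whose closure avoids the excluded values.

\section{Ideals of differential operators}\label{sec:ideals}

\begin{definition}
For $k\geq0$, let $\cJ_k$ be the set of $A\in\Diff_\cV$ which map $C^\infty(\bX)$ into $x^kC^\infty(\bX)$. Let $\cJ_{k,p}$ be its image in $U(\fs_p)$.
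\end{definition}

These are two-sided ideals. Conjugation by $x$ preserves $\Diff_\cV$, and the definition gives
\begin{equation}\label{eq:incl}
 \cJ_k\,x\subseteq x\,\cJ_{k-1},\qquad x\,\cJ_{k-1}P(\nu)\subseteq\cJ_k\qquad(k\ge1).
\end{equation}
The monomial $D^{j,I}=\partial_x^jX_1^{I_1}\cdots X_n^{I_n}$ has \emph{weight} $\ell=j+\sum w_aI_a$. The word \emph{order} keeps its ordinary meaning. Put $E^{j,I}=x^\ell D^{j,I}$.

\begin{lemma}\label{lem:ideal}
Near $p$, the operators $x^{\max(k,\ell)}D^{j,I}$ form a basis of $\cJ_k$ over the smooth functions. In particular the $E^{j,I}$ with $\ell\ge k$ form a basis of $\cJ_{k,p}$.

There are finitely many $A_i\in\cJ_k$ of order at most $k$ such that every element of $\cJ_k$ of order at most $k+m$ equals $\sum C_iA_i$, with $C_i\in\Diff_\cV$ of order at most $m$.
\end{lemma}

\begin{proof}
The $E^{j,I}$ are a local basis of $\Diff_\cV$. An operator maps smooth functions into $x^kC^\infty(\bX)$ exactly when its coefficients in the basis $D^{j,I}$ are divisible by $x^k$. This proves the first statement.

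Take the $A_i$ to generate, over $C^\infty(\bX)$, the elements of $\cJ_k$ of order at most $k$. The identities
\begin{equation}\label{eq:peel}
 E^{j+1,I}=(E_0-\ell)E^{j,I},\qquad E^{j,I}=E_aE^{j,I'}
\end{equation}
hold when $X_a$ is the first tangential factor of $D^{j,I}$ and $I'$ is obtained by removing it. A monomial of order at least $k$ has weight at least $k$. So \eqref{eq:peel} lowers the order to $k$ without leaving $\cJ_k$.
\end{proof}

Fix such generators for each $k$. For a positive function $\omega$ on $X$, put
\[ \|u\|^2_{k,m,\omega}=\sum_i\|\omega A_iu\|^2_{\cH^m}. \]
We use only the sequences of weights
\begin{equation}\label{eq:weights}
 \omega_n=x^{-\gamma}\qquad\text{or}\qquad \omega_n=x^{-\gamma+1/n}(x+\epsilon_n)^{-2/n},\quad 0<\epsilon_n<1 .
\end{equation}
In both cases
\begin{equation}\label{eq:conj}
 \omega_nE\omega_n^{-1}=E+\gamma c(E)+O(1/n)\qquad(E\in\cV),
\end{equation}
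where the error is a function, bounded with all its $\cV$-derivatives independently of $\epsilon_n$.

The commutator $[\cL(\nu),A_i]$ lies in $\cJ_k$ and has order at most $k+1$. By Lemma \ref{lem:ideal} there are first order operators $C_{ij}(\nu)\in\Diff_\cV$, polynomial in $\nu$, with
\begin{equation}\label{eq:system}
 \cL(\nu)A_i+\sum_jC_{ij}(\nu)A_j=A_i\,xP(\nu).
\end{equation}
Thus the vector $(\omega_nA_iu)_i$ solves a uniformly elliptic system. Using \eqref{eq:incl}, we obtain for $k,m\ge1$
\begin{equation}\label{eq:elliptic}
 \|u\|_{k,m+1,\omega_n}\le C\bigl(\|P(\nu)u\|_{k-1,m,x\omega_n}+\|u\|_{k,0,\omega_n}\bigr)
\end{equation}
whenever the right side is finite. The constant is uniform in $n$ and locally uniform in $\nu$.

\begin{definition}
Write $\|u\|_{k,m}$ for the norm with $\omega=x^{1/2-k}$, and $\cE^k_m$ for the completion of $C^\infty(\bX)$ in this norm.
\end{definition}

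By \eqref{eq:incl}, $P(\nu):\cE^k_{m+1}\to\cE^{k-1}_m$ is a holomorphic family of bounded operators. The norm $\|u\|_{k,0}$ controls $D^{j,I}u$ in $L^2(dx\,dy)$ for $\ell\le k$. Hence these norms together define the topology of $C^\infty(\bX)$.

\section{The Rockland condition I: Model solutions}\label{sec:I}

In this section $p$ and $\nu$ are fixed, and $P_p=x^{-1}\cL_p(\nu)$. The following definition records the relations among the functions $x^{-\gamma}Au$ when $P_pu=0$.

\begin{definition}
Let $k\geq1$ and $-2\re\nu<\gamma<k$. A \emph{model solution} of type $(k,\gamma)$ is a unitary representation $\rho$ of $S_p$, together with a nonzero linear map $W$ from $\cJ_{k,p}$ to its smooth vectors, such that
\begin{align*}
 W(EA)&=\bigl(\rho(E)+\gamma c(E)\bigr)W(A) &&(E\in\fs_p,\ A\in\cJ_{k,p}),\\
 W(xAP_p)&=0&&(A\in\cJ_{k-1,p}).
\end{align*}
\end{definition}

The \emph{depth} of a nontrivial irreducible representation $\pi$ of $N_p$ is the largest $d$ with $\pi(\fn_p^d)\ne0$. By Schur's lemma $\fn_p^d$ acts by scalars. So the dilations act freely on these representations, with a Borel cross-section obtained by normalizing the scalars. By Mackey's theorem on semidirect products, every irreducible unitary representation of $S_p$ is therefore either a character trivial on $N_p$, or one of the representations $\rho_\pi$ on $L^2((0,\infty),\frac{dx}x;\cK_\pi)$.

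\begin{lemma}\label{lem:model}
Given a model solution of type $(k,\gamma)$, there are a nontrivial irreducible $\pi$ and a nonzero smooth map $u:(0,\infty)\to\cK^\infty_\pi$ with
\begin{equation}\label{eq:u}
 \rho_\pi(\cL_p(\nu))u=0,\qquad x^{-\gamma}\rho_\pi(A)u\in L^2(\tfrac{dx}x)\quad\text{for all }A\in\cJ_{k,p}.
\end{equation}
If $\rho$ vanishes on $\bigoplus_{i\ge d}\fn_p^i$, then $\pi$ can be taken of depth less than $d$.
\end{lemma}

\begin{proof}
Restrict to the separable subrepresentation generated by the image of $W$, and write it as a direct integral of irreducibles. The infinitesimal generators decompose with it, and the definition involves only countably many relations. So some irreducible component is again a model solution, and we can choose it to vanish on any given ideal on which $\rho$ vanishes. We may thus assume $\rho$ irreducible.

Suppose that $\rho$ is a character, and put $\beta=\gamma+\rho(E_0)$, so that $\re\beta=\gamma$. By \eqref{eq:peel},
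\[ W(E^{j+1,I})=(\beta-\ell)W(E^{j,I})\qquad(\ell\ge k), \]
and $\beta-\ell\neq0$ because $\gamma<k$. If $I\ne0$, then $W(E^{j,I})=\rho(E_a)W(E^{j,I'})=0$ for $j\geq k$, and hence whenever $\ell\geq k$. Modulo the basis elements with $I\ne0$,
\[ x^k\partial_x^{k-1}P_p\equiv-(E_0+2\nu)E^{k,0}. \]
Thus $(\beta+2\nu)W(E^{k,0})=0$. Since $\gamma>-2\re\nu$, we get $W=0$, a contradiction.

So $\rho=\rho_\pi$. Its smooth vectors are smooth maps $(0,\infty)\to\cK_\pi^\infty$. Let $D$ be a polynomial in $\partial_x$ and $\fn_p$, homogeneous of weight $\ell\ge k$, and put $w_D=x^{\gamma-\ell}W(x^\ell D)$. Writing $\pi(\partial_x)=\partial_x$, the first relation becomes $w_{D'D}=\pi(D')w_D$.

Choose $Z$ in the layer given by the depth of $\pi$, so that $\pi(Z)=\zeta$ is a nonzero scalar. Set $u=\zeta^{-k}w_{Z^k}$. The operator $\ad Z$ is nilpotent on $D$, and $\pi((\ad Z)^iD)=0$ for $i\ge1$. For large $m$ we therefore have
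\[ \zeta^mw_D=w_{Z^mD}=\sum_i\binom mi\pi\bigl((\ad Z)^iD\bigr)w_{Z^{m-i}}=\zeta^m\pi(D)u . \]
Hence $W(A)=x^{-\gamma}\rho_\pi(A)u$, and $u\neq0$. The second relation, with $A$ a power of $\delta_xZ$, gives $\rho_\pi(\cL_p(\nu))u=0$.
\end{proof}

\begin{proposition}\label{prop:model}
If a model solution exists, then $\nu\in\Sigma$.
\end{proposition}

\begin{proof}
Among all nonzero solutions of \eqref{eq:u}, for all permitted types $(k,\gamma)$, choose one for which the depth $d$ of $\pi$ is smallest. Choose $Z\in\fn^d_p$ as above. For $A\in U(\fs_p)$ and $m\geq k$ we have $(x^dZ)^mA\in\cJ_{k,p}$. So $u$ and all its derivatives decay rapidly as $x\to\infty$.

Fix $k'\ge k$, and let $A_i$ be the generators of $\cJ_{k'}$, frozen at $p$. Put $L=-\sum e_i^2$. In any unitary representation, $(1+L)^{-1}$ gains two derivatives on the Sobolev scale \cite{Nel}. The frozen form of \eqref{eq:system} therefore shows that, if $(\omega_n\rho_\pi(A_i)u)_i$ is in $L^2$, then it is a smooth vector, and each of its Sobolev norms is bounded by a multiple of its $L^2$ norm, uniformly in $n$.

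Let $\gamma^*\ge\gamma$ be the supremum of those $\gamma'<k'$ for which all the $x^{-\gamma'}\rho_\pi(A_i)u$ are in $L^2$. We claim that $\gamma^*=k'$. Suppose not, and take the second weights in \eqref{eq:weights} with exponent $\gamma^*$. The $L^2$ norm $\kappa_n$ of $(\omega_n\rho_\pi(A_i)u)_i$ is finite. For large $n$ it tends to infinity as $\epsilon_n\to0$, by monotone convergence. Choose $\epsilon_n$ so that $\kappa_n\to\infty$, and put
\[ W_n(A)=\kappa_n^{-1}\omega_n\rho_\pi(A)u\qquad(A\in\cJ_{k',p}). \]

Consider the sequences of smooth vectors of $\rho_\pi$ which are bounded in every Sobolev norm, with the limit of the inner products along a free ultrafilter. The group $S_p$ acts on the Hausdorff completion by a unitary representation, in which these sequences are smooth vectors. By \eqref{eq:conj}, $W(A)=(W_n(A))_n$ is a model solution of type $(k',\gamma^*)$.

Since $\kappa_n\to\infty$, the functions $x^dW_n(A)$ tend to zero in $L^2$ on $\{x\ge\epsilon\}$. On $\{x\leq\epsilon\}$ their norm is $O(\epsilon^d)$. So the ideal $\bigoplus_{i\ge d}\fn^i_p$ annihilates the image of $W$, and hence the subrepresentation it generates. By Lemma \ref{lem:model} this contradicts the minimality of $d$. The claim follows.

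For $D$ of weight $\ell\ge k$, take $k'=\ell$ and $\gamma'=\ell-\frac12$. This gives $\pi(D)u\in L^2(dx)$. Replacing $D$ by $Z^kD$ removes the restriction on $\ell$. Thus $u\in\cS_\pi$.
\end{proof}

\section{The Rockland condition II: Limits at the boundary}\label{sec:II}

We first construct a representation of $S_p$ from functions on $X$. Consider the sequences $(f_n)$ which are eventually bounded in each $\cH^m$, and for which $\varphi f_n\to0$ in $\cH$ whenever $\varphi\in C^\infty(\bX)$ vanishes at $p$. Give them the limit inner product along a free ultrafilter, and let $\cD_p$ be the quotient by the null sequences. By interpolation, $\Diff_\cV$ acts on $\cD_p$. A function $\varphi$ acts by the scalar $\varphi(p)$, so the action factors through $U(\fs_p)$. The elements of $\fs_p$ are skew-symmetric, since divergences vanish on $M$.

\begin{lemma}\label{lem:nelson}
This action integrates to a unitary representation of $S_p$ on the completion of $\cD_p$, in which $\cD_p$ consists of smooth vectors.
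\end{lemma}

\begin{proof}
By Nelson's theorem \cite[Theorem 5]{Nel}, a skew-symmetric representation of a Lie algebra on a pre-Hilbert space integrates in this way if $L=-\sum e_i^2$ is essentially self-adjoint. It is thus enough to show that $1+L$ maps $\cD_p$ onto itself.

Let $\widetilde L=d^*d$, with the adjoint taken for the measure of $\cH$. It freezes to $L$, and $G=(1+\widetilde L)^{-1}$ is bounded from $\cH^m$ to $\cH^{m+2}$. For $(f_n)$ and $\varphi$ as above,
\[ \varphi Gf_n=G\varphi f_n+G[\widetilde L,\varphi]Gf_n . \]
The commutator has order one and lies in $x\Diff_\cV$, so $[\widetilde L,\varphi]G$ is compact. As $f_n\to0$ weakly, both terms tend to zero. Hence $(Gf_n)$ defines a preimage of $(f_n)$ in $\cD_p$.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $k\geq1$, $\nu_n\to\nu$ and $-2\re\nu<\gamma<k$, and let $\omega_n$ be as in \eqref{eq:weights}. Suppose that there are functions $u_n$ on $X$ with
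\[ \|u_n\|_{k,0,\omega_n}=1,\qquad \|P(\nu_n)u_n\|_{k-1,m,x\omega_n}\to0\quad\text{for all }m, \]
and with $\omega_nA_iu_n\to0$ in $L^2_{\mathrm{loc}}(X)$. Then $\nu\in\Sigma$.
\end{proposition}

\begin{proof}
By \eqref{eq:elliptic}, $U_n=(\omega_nA_iu_n)_i$ is eventually bounded in each $\cH^m$. By interpolation, $xU_n\to0$ in each $\cH^m$. Along a subsequence, the densities $|U_n|^2$ converge weakly to a probability measure $\sigma$ on $M$. Choose $p$ in its support. Choose real functions $\chi_j\in C^\infty(\bX)$, with supports shrinking to $p$, such that $\int\chi_j^2\,d\sigma=1$.

Fix $j$. The commutator of $\chi_j$ with an element of $\Diff_\cV$ lies in $x\Diff_\cV$. So, as $n\to\infty$, the vector $\chi_jU_n$ has norm tending to $1$, and solves the conjugated system \eqref{eq:system} with a right side tending to zero in every $\cH^m$. It follows that $\limsup_n\|\chi_jU_n\|_{\cH^m}$ is bounded independently of $j$. Choose $n_j$ growing so fast that all these errors, those in \eqref{eq:conj} and those caused by replacing $\nu_{n_j}$ with $\nu$ tend to zero along the diagonal. Then
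\[ W(A)=(\chi_j\omega_{n_j}Au_{n_j})_j \]
defines a nonzero linear map $\cJ_k\to\cD_p$. It satisfies
\[ W(\varphi A)=\varphi(p)W(A),\qquad W(EA)=(E_p+\gamma c(E_p))W(A), \]
and it vanishes on $x\cJ_{k-1}P(\nu)$.

It remains to show that $W(A)$ depends only on $A_p$. By Lemma \ref{lem:ideal}, we need $W(B)=0$ for $B=x^kD^{j,I}$ with $\ell<k$. Here $B'=x^kD^{j+1,I}$ also lies in $\cJ_k$, and $E_0B=kB+xB'$. Therefore
\[ E_0W(B)=(k-\gamma)W(B). \]
Since $E_0$ is skew-symmetric and $k\neq\gamma$, this forces $W(B)=0$. By Lemma \ref{lem:nelson} we have a model solution, and Proposition \ref{prop:model} applies.
\end{proof}

This has two consequences: boundary regularity and a Fredholm estimate.

\begin{proposition}\label{prop:regular}
Let $\nu\notin\Sigma$, $k\geq1$ and $-2\re\nu<\gamma<k$. If $\|u\|_{k,0,x^{-\gamma}}<\infty$ and $P(\nu)u\in C^\infty(\bX)$, then $u\in C^\infty(\bX)$.
\end{proposition}

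\begin{proof}
Let $k'\ge k$. Since $\cJ_{k'}\subseteq\cJ_k$, \eqref{eq:elliptic} gives $\|u\|_{k',0,x^{-\gamma}}<\infty$. Let $\gamma^*$ be the supremum of the $\gamma'<k'$ with $\|u\|_{k',0,x^{-\gamma'}}<\infty$. Suppose $\gamma^*<k'$. As in the proof of Proposition \ref{prop:model}, there are weights $\omega_n$ of exponent $\gamma^*$ for which $\kappa_n=\|u\|_{k',0,\omega_n}$ is finite and tends to infinity. The norms $\|P(\nu)u\|_{k'-1,m,x\omega_n}$ stay bounded, because $P(\nu)u$ is smooth and $\gamma^*<k'$. So $u_n=u/\kappa_n$ contradicts Proposition \ref{prop:limit}. Hence $\gamma^*=k'$, and $\|u\|_{k',0}<\infty$ for every $k'\geq k$.
\end{proof}

\begin{proposition}\label{prop:estimate}
Let $K\subset\CC\setminus\Sigma$ be compact, and let $k\geq1$ satisfy $k-\frac12>-2\re\nu$ on $K$. For all large $m$, there are $C,\epsilon>0$ with
\begin{equation}\label{eq:fredholm}
 \|u\|_{k,m+1}\le C\|P(\nu)u\|_{k-1,m}+C\sum_i\|A_iu\|_{L^2(x\ge\epsilon)}
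\end{equation}
for all $\nu\in K$ and $u\in\cE^k_{m+1}$. In particular $P(\nu):\cE^k_{m+1}\to\cE^{k-1}_m$ has closed range and finite-dimensional kernel.
\end{proposition}

\begin{proof}
By \eqref{eq:elliptic}, it is enough to bound $\|u\|_{k,0}$ by the right side for one value of $m$. If this failed with $m=C=1/\epsilon=n$ for every $n$, then a subsequence of the normalized counterexamples would contradict Proposition \ref{prop:limit}. The last term in \eqref{eq:fredholm} is compact by Rellich's lemma, which gives the final statement.
\end{proof}

\section{The Rockland condition III: Quasimodes}\label{sec:III}

For the converse, we transplant a Schwartz solution to $\bX$. It is convenient to allow functions with values in a Hilbert space. Expanding in an orthonormal basis shows that inequalities between Hilbert seminorms extend to such functions.

Let $|u|_m$ denote the ordinary Sobolev norm of order $m$ on the compact manifold $\bX$. Let $q_k(u)$ be the norm of $\partial_x^ku$ in $L^2([0,\frac12]\times M,dx\,dy)$. Then $q_k(u)\le C\|u\|_{k,0}$.

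\begin{lemma}\label{lem:quasi}
Let $\nu_0\in\Sigma$, $k\ge1$ and $\alpha=1/(r+1)$. For small $h>0$ there are smooth Hilbert space valued functions $u_h$ on $\bX$ such that, for every $m$,
\[ q_k(u_h)=1,\qquad \|P(\nu_0)u_h\|_{k-1,m}=O(h^\alpha),\qquad |u_h|_m=O(h^{k-rm}). \]
Moreover $u_h\to0$ with all derivatives on compact subsets of $X$.
\end{lemma}

\begin{proof}
Let $0\ne u\in\cS_\pi$ solve $\rho_\pi(\cL_p(\nu_0))u=0$. Then $v(x,y)=\pi(y)u(x)$ solves $\cL_p(\nu_0)v=0$ on $[0,\infty)\times N_p$. Each norm $\|D^{j,I}v\|$ is independent of $y$ and decays rapidly in $x$.

Put $\lambda=h^{-\alpha}$. Take cutoffs $\chi\in C_c^\infty([0,\frac12))$ and $\psi\in C_c^\infty(N_p)$, equal to $1$ near the origin. Define $v_h$ on $\bX$ by
\[ v_h(hx,\Theta_hy)=\chi(hx)\,\psi(\delta_{1/\lambda}y)\,v(x,y), \]
extended by zero. From $\Theta_h\circ\delta_\lambda=\Theta_{h\lambda}$ we get
\[ c_{ab}(h,\delta_\lambda y)=\lambda^{w_b-w_a}c_{ab}(h\lambda,y). \]
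So on the support of the cutoff, the coefficients in \eqref{eq:approx} and their left-invariant derivatives are $O(h\lambda^r)=O(\lambda^{-1})$. In the same coordinates, the coefficients of $\cL(\nu_0)$ differ from their values at $p$ by $O(hx+h\lambda)$, with all derivatives. The derivatives of the cutoffs are $O(\lambda^{-1})$.

It follows that the pullback $f$ of $\cL(\nu_0)v_h$ satisfies $(1+x)^mD^{j,I}f=O(\lambda^{-1})$ for all $m,j,I$. As $f$ vanishes at $x=0$, the same is true of $f/x$. The pullback of $P(\nu_0)v_h$ is $h^{-1}f/x$. Integrating, and using the basis in Lemma \ref{lem:ideal}, gives
\[ \|P(\nu_0)v_h\|_{k-1,m}\le C_m\lambda^{-1}h^{1/2-k}(h\lambda)^{Q/2}. \]
In the same way $|v_h|_m\le C_mh^{1/2-rm}(h\lambda)^{Q/2}$. Since $\partial_x^ku\ne0$, the number $q_k(v_h)$ is comparable to $h^{1/2-k}(h\lambda)^{Q/2}$. Take $u_h=v_h/q_k(v_h)$. The last assertion follows from the rapid decay of $u$.
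\end{proof}

\section{The resolvent}\label{sec:resolvent}

We now prove Theorem \ref{thm:main}. If $\nu\notin\Sigma$, then \eqref{eq:fredholm} holds at $\nu$, and therefore at all nearby points. Lemma \ref{lem:quasi} shows that it fails at each point of $\Sigma$. So $\Sigma$ is closed.

Suppose that $\re\nu>0$ and that $u\in\cS_\pi$ is annihilated by $\rho_\pi(\cL_p(\nu))$. Then $x^\nu u$ is a smooth vector of $\rho_\pi$, annihilated by $x^\nu\cL_p(\nu)x^{-\nu}=L+\nu^2$. Since $L\ge0$ and $-\nu^2\notin[0,\infty)$, we get $u=0$. Thus $\Sigma\subseteq\{\re\nu\leq0\}$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
First let $\re\nu>Q/2$, so that $s(Q-s)\notin[0,\infty)$. Then $P(\nu)$ is injective on $C^\infty(\bX)$, because $x^sC^\infty(\bX)\subset L^2(X,d\mathrm{vol}_g)$. For $f\in\dot C^\infty(\bX)$, the function $u=T(\nu)(xf)$ solves $P(\nu)u=f$, and $x^\nu u$ lies in every $\cH^m$ by elliptic regularity. Proposition \ref{prop:regular}, with $\gamma=-\re\nu$, shows that $u\in C^\infty(\bX)$. Together with \eqref{eq:borel}, this proves that $P(\nu)$ is bijective on $C^\infty(\bX)$, and that
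\begin{equation}\label{eq:TP}
 T(\nu)=P(\nu)^{-1}x^{-1}.
\end{equation}

Now let $\Omega'$ be a connected open set, relatively compact in $\Omega$, which meets $\{\re\nu>Q/2\}$. Choose $k$ and $m$ as in Proposition \ref{prop:estimate} for its closure. The family $P(\nu):\cE^k_{m+1}\to\cE^{k-1}_m$ is semi-Fredholm on $\Omega'$, and its kernels consist of smooth functions by Proposition \ref{prop:regular}. Where $\re\nu>Q/2$ it is therefore injective, with closed dense range. So it is Fredholm of index zero throughout $\Omega'$, and the analytic Fredholm theorem gives a finitely meromorphic inverse.

The inverses for different $k$ and $m$ agree on $C^\infty(\bX)$, and $k$ can be arbitrarily large. Thus $P(\nu)^{-1}$ is a finitely meromorphic family on $C^\infty(\bX)$ over all of $\Omega$. Equation \eqref{eq:TP} continues $T$.
\end{proof}

Part (b) needs more than the failure of \eqref{eq:fredholm}, since a continuation might lose derivatives. We show that the loss would be a subharmonic function of $\nu$, so that it cannot appear suddenly on $\partial\Omega$.

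\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Suppose that $T$ extends to $U$. Shrink $U$ so that $\nu_0$ is the only possible pole, of order $d\geq0$, and so that \eqref{eq:borel} is available on $U$. For $f\in C^\infty(\bX)$, the function
\[ F(\nu)f=v(\nu)+T(\nu)\,x\bigl(f-P(\nu)v(\nu)\bigr) \]
is meromorphic on $U$, and equals $P(\nu)^{-1}f$ on $V\cap U$. So it is independent of the choice of $v$, it is linear in $f$, and $F(\nu)$ is a two-sided inverse of $P(\nu)$ on $C^\infty(\bX)$ for $\nu\neq\nu_0$.

The map $f\mapsto(\nu-\nu_0)^dF(\nu)f$, into the Fr\'echet space of holomorphic maps $U\to C^\infty(\bX)$, has closed graph by (a). Hence it is continuous. The polar coefficients of $F$ take values in the sum of the ranges of those of $T$, so they have finite rank. Let $F_0(\nu)$ be the holomorphic part of $F$. The constant Laurent coefficient of $F(\nu)P(\nu)=1$ shows that $1-F_0(\nu_0)P(\nu_0)$ also has finite rank.

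These finitely many operators of finite rank are continuous from a single norm $|\cdot|_{m_0}$ to $C^\infty(\bX)$. Choose $k\ge r(m_0+2)+1$ with $k-\frac12>-2\re\nu$ on $U$. Since $\nu_0\in\Sigma$, we may take $u_h$ from Lemma \ref{lem:quasi}. Put $f_h=P(\nu_0)u_h$. Then $|u_h|_{m_0}$ and $|f_h|_{m_0}$ are $O(h)$, so all finite rank terms contribute $O(h)$. The functions
\[ \phi_h(\nu)=\frac{\log q_k\bigl(F_0(\nu)f_h\bigr)}{\log(1/h)} \]
are subharmonic on $U$, and have the following properties as $h\to0$.
\begin{enumerate}
\item They are locally uniformly bounded above. Indeed, $q_k(F_0(\nu)f)\le C|f|_m$ locally uniformly for some $m$, and $|f_h|_m$ is bounded by a power of $1/h$.
\item $\phi_h(\nu_0)\to0$, because $q_k(F_0(\nu_0)f_h-u_h)=O(h)$.
\item $\limsup\phi_h(\nu)\le-\alpha$ for each $\nu\in V\cap U$. Indeed, $P(\nu)$ is injective on $C^\infty(\bX)$, so Propositions \ref{prop:regular} and \ref{prop:estimate} give $q_k(F(\nu)f_h)\le C\|f_h\|_{k-1,m}=O(h^\alpha)$ for some $m$.
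\end{enumerate}
Let $\phi$ be the upper semicontinuous regularization of $\limsup_{j}\phi_{1/j}$. It is subharmonic \cite[\S3.4]{Ran}, with $\phi(\nu_0)\ge0$ and $\phi\le-\alpha$ on the open set $V\cap U$. But a connected set with more than one point is non-thin at every point of its closure \cite[\S3.8]{Ran}. This means that $\phi(\nu_0)=\limsup_{V\ni\nu\to\nu_0}\phi(\nu)$, a contradiction.
\end{proof}

\section{Graded metrics}\label{sec:graded}

Let $g$ be graded, and let $\Delta_i\in U(\fn_p)$ be minus the sum of the squares of an orthonormal basis of $\fn^i_p$. The equation $\rho_\pi(\cL_p(\nu))u=0$ reads
\begin{equation}\label{eq:ode}
 u''+\frac{1+2\nu}x\,u'=B(x)u,\qquad B(x)=\sum_ix^{2i-2}\pi(\Delta_i).
\end{equation}
For Heisenberg and $H$-type groups, this is the extension problem solved in \cite{FGMT,RT}, and we use the same separation of variables.

\begin{proof}[Proof of Theorem \ref{thm:graded}]
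Let $u\in\cS_\pi$ solve \eqref{eq:ode} with $\re\nu>-\frac12$. Smoothness forces $u'(0)=0$. Pair the equation with $2u'$, take real parts and integrate:
\[ 2(1+2\re\nu)\int_0^\infty\|u'\|^2\,\frac{dx}x+\langle B(0)u(0),u(0)\rangle+\int_0^\infty\langle B'u,u\rangle\,dx=0 . \]
All three terms are nonnegative. Hence $u'=0$, and so $u=0$. This proves the second inclusion in (a).

We next find the contribution of the representations of depth at most two. We may assume $\re\nu\le-\frac12$. A representation of depth one is a character $\xi\ne0$ of $\fn_p^1$. The decaying solution of \eqref{eq:ode} is then $x^{-\nu}K_\nu(|\xi|x)$, where $K_\nu$ is the modified Bessel function. It is smooth at zero exactly when $\nu\in-\frac12-\NN_0$.

A representation of depth two has a character $\tau\neq0$ on $\fn^2_p$, and after a dilation $|\tau|=1$. It is a Schr\"odinger representation twisted by a character $\xi\in\ker J_\tau$. We have $\pi(\Delta_2)=1$, and $\pi(\Delta_1)$ has a basis of smooth eigenvectors with eigenvalues
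\[ \mu=|\xi|^2+\sum_i(2n_i+1)b_i(\tau). \]
On each eigenspace, the decaying solution of \eqref{eq:ode} is
\[ e^{-x^2/2}\,U(a,1+\nu,x^2),\qquad a=\frac{1+\nu}2+\frac\mu4, \]
where $U$ is Tricomi's function \cite[\S13.2]{DLMF}. If $\nu$ is not an integer, this solution has the form $u_1+\Gamma(\nu)\Gamma(a)^{-1}x^{-2\nu}u_2$, with $u_1,u_2$ smooth and $u_2(0)=1$. If $\nu$ is a negative integer, the second term is replaced by a nonzero multiple of $\Gamma(a)^{-1}x^{-2\nu}(\log x)u_2$. So the solution is smooth exactly when $\nu\in-\frac12-\NN_0$ or $a\in-\NN_0$. The latter condition is \eqref{eq:res}.

These representations therefore contribute precisely $\Sigma_2$. This proves (a). It also proves (b), since a closed subset of $(-\infty,-\frac12]$ has connected complement.

If the Levi forms are isospectral, then $\xi=0$ and the $b_i$ take finitely many positive values. So $\Sigma_2$ is discrete, which gives the converse in (c). If they are not, then $\Sigma_2$ contains a half-line. This is clear when some $J_\tau$ has a kernel. Otherwise one of the ordered eigenvalues $b_i$ is continuous and nonconstant on a component of $\{|\tau|=1\}$. For $n_i$ large, \eqref{eq:res} then fills an interval of length greater than $2$, and varying $j$ gives a half-line.

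Finally, suppose that $T$ continues off a closed discrete set. By Theorem \ref{thm:main}(b) with $V=\Omega$, the set $\partial\Omega$ is countable. Its complement is then connected, and so equals $\Omega$. Hence $\Sigma$ is countable, and the Levi forms are isospectral.
\end{proof}

\begin{example}
For the trivial filtration, $\Sigma=-\frac12-\NN_0$. Theorem \ref{thm:main}(a) is then the continuation theorem of \cite{MM,Gui}.
\end{example}

\begin{example}
Let $\theta$ be a contact form on $M^{2d+1}$, let $h$ be any metric on $\ker\theta$, and suppose that near $M$
\[ g=\frac{dx^2}{x^2}+\frac h{x^2}+\frac{\theta^2}{x^4}. \]
The metric is asymptotically complex hyperbolic when all the $b_i$ equal $2$. In that case $\Sigma=(-\frac12-\NN_0)\cup(-1-d-2\NN_0)$. After a change of normalization, this is exactly the set excluded in the theorem of \cite{EMM}, as stated in \cite{GS}.

If the $b_i$ are any other constants, the resolvent still continues off a discrete set. If they are not locally constant, however small their variation, it continues to $\CC\setminus\Sigma_2$ and has a half-line of the real axis as a natural boundary.
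\end{example}

\begin{thebibliography}{FGMT15}

\bibitem[CNQ18]{CNQ} C.~Carvalho, V.~Nistor, and Y.~Qiao. Fredholm conditions on non-compact manifolds: theory and examples. In \emph{Operator theory, operator algebras, and matrix theory}, Oper. Theory Adv. Appl. 267, pages 79--122. Birkh\"auser, 2018.

\bibitem[CP15]{CP} W.~Choi and R.~Ponge. Privileged coordinates and tangent groupoid for Carnot manifolds. Preprint, arXiv:1510.05851, 2015.

\bibitem[Cun26]{Cun} T.~Cunningham. Microlocal analysis and spectral gap for complex hyperbolic manifolds. Preprint, arXiv:2609.28853, 2026.

\bibitem[DS14]{DS} C.~Debord and G.~Skandalis. Adiabatic groupoid, crossed product by $\RR_+^*$ and pseudodifferential calculus. \emph{Adv. Math.}, 257:66--91, 2014.

\bibitem[EMM91]{EMM} C.~L. Epstein, R.~B. Melrose, and G.~A. Mendoza. Resolvent of the Laplacian on strictly pseudoconvex domains. \emph{Acta Math.}, 167:1--106, 1991.

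\bibitem[FGMT15]{FGMT} R.~L. Frank, M.~d.~M. Gonz\'alez, D.~D. Monticelli, and J.~Tan. An extension problem for the CR fractional Laplacian. \emph{Adv. Math.}, 270:97--137, 2015.

\bibitem[GS08]{GS} C.~Guillarmou and A.~S\'a Barreto. Scattering and inverse scattering on ACH manifolds. \emph{J. Reine Angew. Math.}, 622:1--55, 2008.

\bibitem[Gui05]{Gui} C.~Guillarmou. Meromorphic properties of the resolvent on asymptotically hyperbolic manifolds. \emph{Duke Math. J.}, 129:1--37, 2005.

\bibitem[HN79]{HN} B.~Helffer and J.~Nourrigat. Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e. \emph{Comm. Partial Differential Equations}, 4:899--958, 1979.

\bibitem[MM87]{MM} R.~Mazzeo and R.~B. Melrose. Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature. \emph{J. Funct. Anal.}, 75:260--310, 1987.

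\bibitem[Moh26]{Moh} O.~Mohsen. Abstract maximal hypoellipticity and applications. Preprint, arXiv:2601.13741, 2026.

\bibitem[MW00]{MW} R.~J. Miatello and C.~E. Will. The residues of the resolvent on Damek--Ricci spaces. \emph{Proc. Amer. Math. Soc.}, 128:1221--1229, 2000.

\bibitem[Nel59]{Nel} E.~Nelson. Analytic vectors. \emph{Ann. of Math. (2)}, 70:572--615, 1959.

\bibitem[OLBC10]{DLMF} F.~W.~J. Olver, D.~W. Lozier, R.~F. Boisvert, and C.~W. Clark, editors. \emph{NIST handbook of mathematical functions}. Cambridge University Press, 2010.

\bibitem[Ran95]{Ran} T.~Ransford. \emph{Potential theory in the complex plane}. Cambridge University Press, 1995.

\bibitem[RT17]{RT} L.~Roncal and S.~Thangavelu. An extension problem and trace Hardy inequality for the sublaplacian on $H$-type groups. Preprint, arXiv:1708.09258, 2017.

\bibitem[Vas13]{Vas} A.~Vasy. Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces (with an appendix by S.~Dyatlov). \emph{Invent. Math.}, 194:381--513, 2013.

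\bibitem[vEY17]{vEY} E.~van Erp and R.~Yuncken. On the tangent groupoid of a filtered manifold. \emph{Bull. Lond. Math. Soc.}, 49:1000--1012, 2017.

\bibitem[War15]{War} C.~M. Warnick. On quasinormal modes of asymptotically anti-de Sitter black holes. \emph{Comm. Math. Phys.}, 333:959--1035, 2015.

\end{thebibliography}

\end{document}
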